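\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\nb}{\overline\nabla}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
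\title[Rational curves on elliptic Calabi--Yau manifolds]{Density of rational curves on elliptic Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32, 14J27, 14D07, 14E30}
\keywords{Calabi--Yau manifold, rational curve, elliptic fibration, Mordell--Weil group, Noether--Lefschetz locus}

\begin{document}
\begin{abstract}
Let $X$ be a projective Calabi--Yau manifold of any dimension with a fibration in curves of genus one. We prove that the union of the rational curves in $X$ is dense in the Euclidean topology. No section, flatness, or genericity is assumed, and $X$ may have klt singularities if its augmented irregularity vanishes. The curves are sections of elliptic surfaces over rational curves in the base. To produce them, we prove a Noether--Lefschetz density theorem for families of elliptic surfaces over $\PP^1$ with at least $p_g$ moduli.
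\end{abstract}
\maketitle

\section{Introduction}

Diverio, Fontanari, and Martinelli prove that every elliptic Calabi--Yau manifold contains a rational curve \cite[Corollary~1.2]{DFM}, extending a theorem of Oguiso for threefolds \cite{Oguiso}. Anella \cite{Anella} and Lazi\'c and Peternell \cite{LP} obtain a uniruled divisor. The curves found in \cite{DFM,Anella} lie in degenerate fibers, so they stay in a proper closed subset. Does an elliptic Calabi--Yau manifold contain a Zariski dense set of rational curves? Theorem~\ref{thm:main} shows that it always does, and that the curves are dense even in the Euclidean topology.

Density of rational curves is expected on all simply connected Calabi--Yau manifolds. See \cite{VoisinKL} for its relation to the conjectures of Kobayashi and Lang. For elliptic K3 surfaces, Zariski density goes back to Bogomolov and Tschinkel \cite{BT} and was completed by Tayou \cite{Tayou}. Chen, Gounelas, and Liedtke prove it for all projective K3 surfaces \cite[Theorem~A]{CGL}. Chen and Lewis obtain Euclidean density on elliptic K3 surfaces with a non-torsion rational multisection \cite[Theorem~1.6]{CL}. In higher dimension, Clemens's deformation method applies to very general Calabi--Yau hypersurfaces \cite{Clemens}, \cite[\S9]{HT}, but not to a prescribed member of the family. On elliptic Calabi--Yau threefolds, Campana and Winkelmann construct dense entire curves \cite[Theorem~8.7]{CW}.

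All varieties are complex, and \emph{dense} refers to the Euclidean topology. A \emph{Calabi--Yau manifold} is a smooth projective variety with trivial canonical bundle and finite fundamental group. A \emph{genus one fibration} is a surjective morphism of normal projective varieties whose general fiber is a smooth connected curve of genus one. A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one. The \emph{augmented irregularity} $\widetilde q(X)$ is the supremum of $h^1(X',\OO_{X'})$ over all quasi-\'etale covers $X'\to X$. By purity of the branch locus, it vanishes for a Calabi--Yau manifold.

\begin{theorem}\label{thm:main}
Let $X$ be a Calabi--Yau manifold or, more generally, a projective klt variety with $K_X\equiv0$ and $\widetilde q(X)=0$. If $X$ admits a genus one fibration, then the union of the rational curves in $X$ is dense.
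\end{theorem}

A product of elliptic curves shows that the condition on $\widetilde q$ cannot be dropped. By Koll\'ar's criterion \cite[Corollary~11]{KollarCY}, the theorem applies to every Calabi--Yau $n$-fold with a nef divisor $D$ of numerical dimension $n-1$ such that $D^{n-2}\cdot c_2(X)\neq0$.

To find the curves, we pull the fibration back to rational curves in the base. By an \emph{elliptic surface} we mean a smooth projective surface $Y$ with a genus one fibration $Y\to\PP^1$. It need not be relatively minimal or have a section. A \emph{family} of elliptic surfaces over a smooth irreducible variety $M$ is a smooth projective morphism $\cY\to M$ with an $M$-morphism $\cY\to M\times\PP^1$ that makes each fiber $Y_s$ an elliptic surface. The family \emph{has at least $k$ moduli} if, in some nonempty Zariski open subset of $M$, each isomorphism class of Jacobian fibrations occurs on a set of codimension at least $k$. Here isomorphisms may act on $\PP^1$.

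\begin{theorem}\label{thm:NL}
Let $(Y_s)_{s\in M}$ be a family of elliptic surfaces without multiple fibers, with geometric genus $p_g\geq1$. If the family has at least $p_g$ moduli, then there is a dense set of $s\in M$ for which the union of the sections of $Y_s\to\PP^1$ is dense in $Y_s$.
\end{theorem}

In the full moduli space of Jacobian elliptic surfaces, density of the Noether--Lefschetz locus is due to Cox \cite{Cox}, and Park treats higher jumps of the Mordell--Weil rank \cite{Park}. Greer counts sections over lines in general Weierstrass models by Noether--Lefschetz theory \cite{Greer}. Khelifa and Urbanik give dimension criteria for the density of Hodge loci in terms of the generic Hodge datum \cite{KU}. Theorem~\ref{thm:NL} needs no information on monodromy, reducible fibers, or sections. Its proof uses Green's infinitesimal criterion \cite[\S5]{CHM}. We verify the criterion at the critical points of the $j$-function, following Shepherd-Barron's idea of computing the derivative of the period map there \cite{SB}, which Park also uses.

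The count of moduli explains the role of the Calabi--Yau condition. On a base $B$ of dimension $d$, a free rational curve of anticanonical degree $\chi$ moves with $\chi+d-3$ parameters, and the surface over it has $p_g=\chi-1$. For $d\geq2$ there are enough parameters, provided that they all change the surface. Proposition~\ref{prop:effective} finds curves with this property when $B$ is Fano of Picard number one. We reduce to that case through a tower of Mori fiber spaces, as in the work of Birkar, Di Cerbo, and Svaldi on boundedness \cite{BDS}.

The base may be singular, and we need the following theorem. A nonconstant morphism from $\PP^1$ to a smooth variety is \emph{free} if the pullback of the tangent bundle is globally generated.

\begin{theorem}[{Xu \cite[Theorem~1.1]{Xu}}]\label{thm:free}
For every klt Fano variety $B$ of positive dimension, there is a free morphism $\PP^1\to B_{\mathrm{reg}}$.
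\end{theorem}

This is a recent preprint result, also obtained by Chen and Tseng \cite[Corollary~6.2]{CT}. When $\dim X=3$ we use it only for surfaces, where it is due to Keel and McKernan \cite{KMc}.

Section~\ref{sec:sections} treats a single elliptic surface, and Section~\ref{sec:NL} proves Theorem~\ref{thm:NL}. Section~\ref{sec:models} chooses a birational model of the base, Section~\ref{sec:fano} settles the case of a Fano base, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\section{Sections of an elliptic surface}\label{sec:sections}

Let $Y\to\PP^1$ be an elliptic surface with fiber class $F$, and put $\chi:=\chi(\OO_Y)$. Its Jacobian surface $J$ has a minimal Weierstrass equation
\[ y^2=x^3+ax+b,\qquad a\in H^0(\PP^1,\OO(4\chi)),\quad b\in H^0(\PP^1,\OO(6\chi)). \]
Suppose that $\chi>0$. Then the isomorphism class of $J\to\PP^1$ corresponds to the $\mathrm{GL}_2$-orbit of $(a,b)$, and $H^1(Y,\R)=0$. A genus one curve and its Jacobian have the same space of holomorphic differentials. In an affine coordinate $t$ on $\PP^1$, the holomorphic two-forms on $Y$ and on $J$ are therefore
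\begin{equation}\label{eq:forms} \omega_h:=h(t)\,dt\wedge\frac{dx}{y},\qquad h\in\C[t],\quad \deg h\leq\chi-2. \end{equation}
In particular $p_g=\chi-1$. See \cite[Chapter~V]{BHPV} for these facts. An ample divisor $H$ with $k:=H\cdot F$ defines a rational map
\begin{equation}\label{eq:psi} \psi:Y\dashrightarrow J,\qquad u\longmapsto \bigl[H|_{Y_t}-ku\bigr]\quad\text{for }u\in Y_t, \end{equation}
which has degree $k^2$ on each smooth fiber $Y_t$.

The first lemma is the argument of Chen and Lewis \cite{CL} based on Kronecker's theorem.

\begin{lemma}\label{lem:multiples}
Suppose that $\chi>0$, that $Y$ has a section $C$, and that $J$ has a non-torsion section $Q$. Then the union of the sections $C+iQ$, for $i\in\Z$, is dense in $Y$.
\end{lemma}
\begin{proof}
Let $U\subset\PP^1$ be the locus of smooth fibers. On its universal cover, write the fibers of $J$ as $\C/(\Z+\Z\tau)$ with $\tau$ holomorphic. Lift $Q$ to a holomorphic function $\beta_1+\beta_2\tau$, where $\beta_1,\beta_2$ are real-valued and real analytic.

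Suppose that a nontrivial integral relation among $1,\beta_1,\beta_2$ holds identically. After a change of lattice basis, $\beta_2$ is constant. Then $\beta_1$ is real and holomorphic, hence also constant. Thus $Q$ is a monodromy invariant point of $\R^2/\Z^2$. Since $H^1(Y,\R)=0$, the invariant cycle theorem shows that the monodromy fixes no nonzero vector of $\R^2$. The closed subgroup of invariant points is therefore finite, and $Q$ is torsion, a contradiction.

Each nontrivial relation thus holds only on a nowhere dense closed set. By Baire's theorem, $1,\beta_1,\beta_2$ are independent over $\Q$ at a dense set of points. By Kronecker's theorem, the multiples of $Q$ are dense in the fibers over these points.
\end{proof}

\begin{lemma}\label{lem:primitive}
If $\chi>0$ and $Y$ has no multiple fibers, there is a class $\lambda_0\in H^2(Y,\Z)$ with $\lambda_0\cdot F=1$.
\end{lemma}
\begin{proof}
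We may assume that $Y$ is relatively minimal, so $K_Y\sim(\chi-2)F$. If there is no such class, Poincar\'e duality gives $F=eG$ modulo torsion, with $G$ integral and $e\geq2$. By the Lefschetz $(1,1)$ theorem, $G$ is a divisor class. Riemann--Roch gives $\chi(\OO_Y(G))=\chi>0$, so $G$ or $K_Y-G$ is effective. An effective divisor numerically proportional to $F$ is a sum of rational multiples of fibers, by Zariski's lemma. The coefficients are integers because no fiber is multiple. Hence $1/e\in\Z$, a contradiction.
\end{proof}

Density of rational curves is a birational property of projective varieties, and it passes to the target of a dominant generically finite rational map. We use both facts without further comment. The case of surfaces follows from \cite{CGL,CL}, and we include the deduction.

\begin{proposition}\label{prop:K3}
Rational curves are dense in every projective K3 surface $Y$ with a genus one fibration.
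\end{proposition}
\begin{proof}
By \cite[Theorem~A]{CGL}, $Y$ contains infinitely many rational curves $R$, and all but finitely many are horizontal. For such a curve, base change to the normalization of $R$ gives an elliptic surface $Y_R$ with a tautological section $C$. It dominates $Y$, so $p_g(Y_R)>0$ and $\chi(\OO_{Y_R})>0$. By Lemma~\ref{lem:multiples}, it suffices to find $R$ for which the section $\psi(C)$ of the Jacobian of $Y_R$ is not torsion.

The order $N$ of a torsion section on a Jacobian elliptic surface over $\PP^1$ with $\chi>0$ is bounded. Indeed, if $j$ is nonconstant, then $\PP^1$ dominates the modular curve $X_1(N)$. If $j$ is constant, there is an additive fiber, and the torsion embeds in its component group. The curves $R$ with $\psi(C)$ torsion therefore lie in $\psi^{-1}(J[N_0])$ for a fixed $N_0$, so they are finite in number.
\end{proof}

\section{Variation of periods and Noether--Lefschetz loci}\label{sec:NL}

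For a family of smooth projective varieties over $M$ and $v\in T_sM$, let $\nb_v:H^{p,q}\to H^{p-1,q+1}$ be the map induced by the Gauss--Manin connection. By Griffiths's formula, it is contraction with the Kodaira--Spencer class of $v$.

\begin{proposition}\label{prop:IVHS}
Under the hypotheses of Theorem~\ref{thm:NL}, for every $s$ in a nonempty Zariski open subset of $M$ there is a linear form $\Lambda$ on $H^{1,1}(Y_s)$ for which the map
\begin{equation}\label{eq:injective} H^{2,0}(Y_s)\longrightarrow T_s^*M,\qquad \omega\longmapsto\bigl(v\mapsto\Lambda(\nb_v\omega)\bigr), \end{equation}
is injective.
\end{proposition}
\begin{proof}
We freely shrink $M$ and replace it by \'etale covers. Let $J_s$ be the Jacobian surface of $Y_s$ and $j_s$ its $j$-function. Suppose that $Y'_s$ is a family of smooth projective surfaces with a family of dominant rational maps $Y'_s\dashrightarrow J_s$. Pushing forward along \eqref{eq:psi} and pulling back gives a morphism of variations of Hodge structure $H^2(Y_s)\to H^2(Y'_s)$. It commutes with $\nb$ and sends $\omega_h$ to a fixed nonzero multiple of the pullback $\omega'_h$ of the form \eqref{eq:forms} on $J_s$. It therefore suffices to find a linear form $\Lambda$ on $H^{1,1}(Y'_s)$ such that
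\begin{equation}\label{eq:goal} \Lambda(\nb_v\omega'_h)=0\ \text{ for all }v\in T_sM\quad\Longrightarrow\quad h=0. \end{equation}

\smallskip
\emph{Case 1: $j_s$ is nonconstant for general $s$.}
We may assume that the $j_s$ form a morphism $M\times\PP^1\to\PP^1$. We may also assume that the points which are critical for $j_s$ or carry a singular fiber of $J_s$ are given by disjoint sections $z:M\to M\times\PP^1$, each with constant ramification index and Kodaira type. Put $c_z(s):=j_s(z(s))$. After shrinking $M$, each $c_z$ is either identically $0$, $1728$, or $\infty$, or takes none of these values. Let $Z$ be the set of sections of the second kind.

We claim that the differentials $dc_z$, for $z\in Z$, span a space of dimension at least $p_g$ at a general point $s_0$. Let $S$ be a small connected neighborhood of $s_0$ in its fiber under $(c_z)_{z\in Z}$. Over $S$, the covers $j_s$ have fixed branch points. Hence $j_s=j_{s_0}\circ\gamma_s$ with $\gamma_s\in\mathrm{PGL}_2$ continuous in $s$ and $\gamma_{s_0}=1$. If $z(s)$ carries a singular fiber, then $\gamma_s(z(s))$ stays in a fixed fiber of $j_{s_0}$, so it is constant. After transport by $\gamma_s$, the fibrations $J_s$ and $J_{s_0}$ thus have the same $j$-function and the same Kodaira type at every point. They differ by a quadratic twist. A ramified quadratic twist changes the Kodaira type, so this twist is unramified on $\PP^1$ and hence trivial. By hypothesis $S$ has codimension at least $p_g$, which proves the claim.

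For $z\in Z$, the fiber of $J_s$ at $z(s)$ is smooth or of type $I_0^*$. Let $D_s\to\PP^1$ be the double cover branched at the $I_0^*$ points in $Z$, and at one auxiliary general point if their number is odd. If there are no such points, put $D_s=\PP^1$. Let $Y'_s\to D_s$ be the relatively minimal model of the pullback of $J_s$.

Fix $z\in Z$ and a point $z'(s)\in D_s$ over $z(s)$. The fiber $E$ of $Y':=Y'_s$ over $z'(s)$ is smooth with invariant $c_z(s)$, and the $j$-function of $Y'$ is critical at $z'(s)$. Since $c_z(s)\neq0,1728$, the invariant $j$ is a coordinate on the deformation space of $E$. Hence the Kodaira--Spencer class of $Y'\to D_s$ vanishes at $z'(s)$, which means that
\[ 0\longrightarrow T_E\longrightarrow T_{Y'}|_E\longrightarrow N_{E/Y'}\longrightarrow0 \]
splits. Restriction to $E$, followed by a retraction $T_{Y'}|_E\to T_E$, defines
\[ \Lambda_z:H^{1,1}(Y')=H^1(Y',T_{Y'}\otimes K_{Y'})\longrightarrow H^1(E,T_E\otimes K_{Y'}|_E)\cong\C. \]
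The curve $E$ deforms with $Y'$ as $s$ varies. The restriction to $E$ of the Kodaira--Spencer class $\kappa_{Y'}(v)$ is therefore the image of $\kappa_E(v)\in H^1(E,T_E)$. It follows that $\Lambda_z(\nb_v\omega'_h)=\pm\,\kappa_E(v)\otimes\omega'_h|_E$.

Choose the coordinate $t$ so that all points $z(s)$ are finite. Then $\omega'_h|_E$ is $h(z(s))$ times a nonzero section. This is clear at a smooth fiber of $J_s$. At an $I_0^*$ fiber, put $t-z(s)=u^2$ and $(x,y)=(u^2x',u^3y')$, which gives $\omega'_h=2h\,du\wedge dx'/y'$. After rescaling $\Lambda_z$, we obtain
\begin{equation}\label{eq:rankone} \Lambda_z(\nb_v\omega'_h)=h(z(s))\,dc_z(v). \end{equation}

Choose $z_1,\dots,z_{p_g}\in Z$ with independent differentials $dc_{z_i}$, and put $\Lambda:=\sum_i\Lambda_{z_i}$. If $\Lambda(\nb_v\omega'_h)=0$ for all $v$, then \eqref{eq:rankone} shows that $h$ has $p_g=\chi-1$ distinct zeros. Since $\deg h\leq\chi-2$, this proves \eqref{eq:goal}.

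\smallskip
\emph{Case 2: every $j_s$ is a constant $j(s)$.}
Choose $t$ so that the fiber at infinity is smooth. Up to a constant, the discriminant of $J_s$ is
\[ \delta(t)=\prod_{i=1}^N(t-z_i)^{e_i},\qquad 0<e_i<12,\quad\sum_ie_i=12\chi, \]
where we may assume that $N$ and the $e_i$ do not depend on $s$. Both $a^3$ and $b^2$ are constant multiples of $\delta$. Thus $J_s$ is determined by the points $z_i$ and by $j(s)$. Put $\Sigma:=\sum_iz_i$, and let $\kappa:T_sM\to H^1(\PP^1,T_{\PP^1}(-\Sigma))$ be the Kodaira--Spencer map of the pointed line. By hypothesis, $(\kappa,dj)$ has rank at least $\chi-1$ at a general point.

Let $D$ be the smooth projective model of a component of $w^{12}=\delta(t)$. It is a cyclic cover of $\PP^1$ branched exactly over $\Sigma$. The substitution $(x,y)=(w^2x',w^3y')$ gives a dominant rational map $Y':=D\times E\dashrightarrow J_s$, where $E$ is an elliptic curve with invariant $j(s)$. Put $\zeta:=dx'/y'$ and
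\[ \alpha_h:=\frac{h\,dt}{w}\quad(\deg h\leq\chi-2),\qquad \eta_g:=\frac{g\,w\,dt}{\prod_i(t-z_i)}\quad(\deg g\leq N-\chi-2). \]
The conditions on the $e_i$ show that $\alpha_h$ and $\eta_g$ are holomorphic on $D$. We have $\omega'_h=\alpha_h\otimes\zeta$ and
\begin{equation}\label{eq:leibniz} \nb_v\omega'_h=\nb_v\alpha_h\otimes\zeta+\alpha_h\otimes\nb_v\zeta. \end{equation}

The dual of $H^1(T_{\PP^1}(-\Sigma))$ consists of the quadratic differentials $q(t)\,dt^2/\prod_i(t-z_i)$ with $\deg q\leq N-4$. We identify it with this space of polynomials. The Kodaira--Spencer class of $D$ is the image of $\kappa(v)$ in the invariant part of $H^1(D,T_D)$. Hence $\int_D\eta_g\wedge\nb_v\alpha_h$ is a fixed nonzero multiple of $\langle\kappa(v),gh\rangle$. The two terms of \eqref{eq:leibniz} lie in different K\"unneth summands of $H^{1,1}(Y')$. For any $g$ as above and any linear form $\theta$ in $h$, there is therefore a $\Lambda$ with
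\begin{equation}\label{eq:isotrivial} \Lambda(\nb_v\omega'_h)=\langle\kappa(v),gh\rangle+\theta(h)\,dj(v). \end{equation}
Let $A$ be the annihilator of the image of $\kappa$, a space of polynomials of dimension $N-3-\operatorname{rank}\kappa$.

Suppose first that $\operatorname{rank}\kappa\geq\chi-1$. Then $0\leq\dim A\leq N-\chi-2$. Let $g$ have $N-\chi-2$ general zeros. No nonzero element of $A$ vanishes at all of them, so $gh\in A$ implies $h=0$. Taking $\theta=0$ proves \eqref{eq:goal}.

Otherwise $\operatorname{rank}\kappa=\chi-2$, and some $v_0$ satisfies $\kappa(v_0)=0$ and $dj(v_0)\ne0$. Since $j$ varies, all singular fibers of the general $J_s$ have type $I_0^*$. Thus $N=2\chi$ and $\dim A=\chi-1$. If $g$ has $\chi-2$ general zeros, then $\{h:gh\in A\}$ has dimension at most one. Choose $\theta$ injective on this space. If \eqref{eq:isotrivial} vanishes for all $v$, then taking $v=v_0$ gives $\theta(h)=0$. Hence $gh\in A$, and so $h=0$.
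\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NL}]
Shrink $M$ so that Proposition~\ref{prop:IVHS} holds at every point and the irreducible components of the fibers of $Y_s\to\PP^1$ deform locally with $s$. Let $U\subset M$ be any contractible open set, and identify the groups $H^2(Y_s,\Z)$ for $s\in U$. We show that $U$ contains a parameter as in the theorem.

Fix $s_0\in U$. The form $\Lambda$ is cup product with a class $\lambda\in H^{1,1}(Y_{s_0})$. Since $\lambda\cdot\nb_v\omega=-\nb_v\lambda\cdot\omega$, the injectivity of \eqref{eq:injective} says that
\[ \nb\lambda:T_{s_0}M\longrightarrow H^{0,2}(Y_{s_0}) \]
is surjective. This is a Zariski open condition on $\lambda$, so it also holds for some real $(1,1)$-class. By Green's criterion \cite[Proposition~5.20 and its proof]{Voisin}, the map
\[ \{(s,\lambda):s\in U,\ \lambda\in H^{1,1}(Y_s)_\R\}\longrightarrow H^2(Y_{s_0},\R),\qquad(s,\lambda)\longmapsto\lambda, \]
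is a submersion wherever $\nb\lambda$ is surjective. The image $\Omega$ of that locus is a nonempty open cone.

Let $H$ be a relatively ample class and put $k:=H\cdot F$. As $H$ has type $(1,1)$ everywhere, $\Omega+\R H=\Omega$. Hence $\Omega\cap F^\perp$ is a nonempty open cone in $F^\perp$. It contains arbitrarily large balls, so it meets every translate of the lattice of integral classes in $F^\perp$. Apply this to the translate by $\lambda_0-H/k$, with $\lambda_0$ from Lemma~\ref{lem:primitive}, and add $H/k$. We obtain an integral class $\lambda\in\Omega$ with $\lambda\cdot F=1$.

Choose $s\in U$ at which $\lambda$ has type $(1,1)$ and $\nb\lambda$ is surjective. Then $\lambda$ is the class of a line bundle of degree one on the generic fiber of $Y_s\to\PP^1$. By Riemann--Roch on that fiber, there is a section $C$ such that $\lambda-[C]$ is a combination of fiber components. Suppose that the section $\psi(C)=[H-kC]$ of $J_s$ is torsion. Then $\lambda$ is a rational combination of $H$ and fiber components. These classes remain of type $(1,1)$ near $s$, so $\nb\lambda=0$. This contradicts surjectivity, since $p_g\geq1$. Lemma~\ref{lem:multiples} now applies to $Y_s$.
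\end{proof}

\begin{example}\label{ex:kodaira}
Theorem~\ref{thm:NL} also applies in positive Kodaira dimension. Let $\pi:X\to\PP^3$ be the Weierstrass fibration given by general forms $a,b$ of degrees $20,30$. Then $X$ is a smooth fourfold with $K_X=\pi^*\OO(1)$, so $\kappa(X)=3$. The surface over a general line has $p_g=4$.

Consider the map $u\mapsto(a\circ u,b\circ u)$ on the eight-dimensional space of linear embeddings $u:\C^2\to\C^4$. Its differential at the standard embedding is injective if the eight forms $t_i\,\partial b/\partial t_l$, with $0\leq i\leq1$ and $0\leq l\leq3$, are independent on the line $t_2=t_3=0$. For $b=t_0^{30}+t_1^{30}+t_2t_0^{26}t_1^3+t_3t_0^{24}t_1^5$ they restrict to multiples of distinct monomials, so they are independent for general $b$. The surfaces over lines thus have $8-4=4$ moduli, and rational curves are dense in $X$.
\end{example}

\section{Volume forms and models of the base}\label{sec:models}

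Let $K$ be a function field of transcendence degree $d$ over $\C$, and let $\cE$ be a smooth projective curve of genus one over $K$ with Jacobian $y^2=x^3+ax+b$. A \emph{total space} of $\cE$ is a smooth projective variety with function field $K(\cE)$. Every holomorphic $(d+1)$-form on a total space can be written as
\[ \sigma=\xi\wedge\frac{dx}{y} \]
with $\xi$ a rational $d$-form of $K$. Fix $\xi\neq0$.

Let $P$ be a divisorial valuation of $K$. Let $\ell_P$ be the least integer such that $\ord_Pa+4\ell_P\geq0$ and $\ord_Pb+6\ell_P\geq0$, and put
\[ \nu_P:=\ord_P\xi+\ell_P. \]
Let $F_P$ be the closed fiber of the minimal regular model of $\cE$ over the valuation ring of $P$, and let $m_P$ be its multiplicity. On this model, Kodaira's canonical bundle formula \cite[\S V.12]{BHPV}, \cite[Theorem~3.1]{LLR} reads
\begin{equation}\label{eq:kodaira} \dv\sigma=\Bigl(\nu_P+1-\frac1{m_P}\Bigr)F_P. \end{equation}
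A divisorial valuation of $K(\cE)$ is either trivial on $K$, in which case $\sigma$ has order zero, or has its center in some $F_P$. Therefore $\sigma$ is holomorphic on a total space if and only if $\nu_P\geq0$ for all $P$. This condition is the same for $\cE$ and for its Jacobian.

By Kodaira's classification, $m_P=1$ if and only if $F_P$ has a reduced component, that is, $\cE$ has a point over the strict henselization at $P$. Suppose that $P$ is a prime divisor on a normal model $B$ of $K$, and that $f:X\to B$ is a total space mapping to $B$. It follows that
\begin{equation}\label{eq:smooth} m_P=1\quad\Longleftrightarrow\quad f\text{ is smooth at some point over the generic point of }P. \end{equation}

\begin{definition}\label{def:crepant}
A normal projective model $B$ of $K$ is a \emph{crepant base} of $\cE$ if, for some $\xi$, we have $\nu_P\geq0$ for every divisorial valuation $P$, and $\nu_P=0$, $m_P=1$ for every prime divisor $P$ on $B$.
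\end{definition}

On a crepant base, put $L:=\sum_{P\subset B}\ell_PP$. Then
\begin{equation}\label{eq:L} K_B=\dv\xi=-L,\qquad a\in H^0(B,4L),\qquad b\in H^0(B,6L). \end{equation}
The next lemma is a form of the canonical bundle formula for elliptic fibrations \cite{NakayamaW}.

\begin{lemma}\label{lem:boundary}
Let $B$ be a crepant base, let $g$ be a general linear combination of $a^3$ and $b^2$, and put $\Delta:=L+\frac1{12}\dv g$. Then $\Delta$ is effective, $(B,\Delta)$ is klt, and $K_B+\Delta\sim_\Q0$. Every valuation $P$ with $\nu_P=0$ has log discrepancy at most one for $(B,\Delta)$.
\end{lemma}
\begin{proof}
We have $K_B+\Delta=\frac1{12}\dv g$. On a higher model $B'$, the crepant pullback of $\Delta$ is thus $\frac1{12}\dv g-\dv\xi$. Its coefficient at $P$ is
\[ \tfrac1{12}(\ord_Pg+12\ell_P)-\nu_P, \]
which is nonnegative when $\nu_P=0$. It remains to check the klt condition.

Choose $B'$ smooth, such that $j$ is a morphism on $B'$ and the divisors of $\xi$ and of the nonzero functions among $a,b$ have jointly simple normal crossing support. Then $\dv g$ is the sum of $\min(3\dv a,2\dv b)$ and a general fiber of $j$, which is empty if $j$ is constant. By Bertini's theorem, the crepant pullback has simple normal crossing support. Its coefficient along the fiber of $j$ is $1/12$. The other coefficients are less than one, since $\nu_P\geq0$ and the minimality of $\ell_P$ gives $\min(3\ord_Pa,2\ord_Pb)+12\ell_P<12$.
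\end{proof}

\begin{proposition}\label{prop:base}
Let $X$ be a projective variety with canonical singularities, $K_X\sim0$, and $\widetilde q(X)=0$. Then the generic fiber $\cE$ of any genus one fibration $X\to B_0$ has a $\Q$-factorial crepant base $B$ such that $K_B$ is not pseudoeffective.
\end{proposition}
\begin{proof}
Let $\sigma$ generate the canonical sheaf of $X$. It is holomorphic on a resolution, so $\nu_P\geq0$ for all $P$. Each vertical prime divisor on $X$ restricts to a multiple of a divisorial valuation of $K=\C(B_0)$. Let $\mathcal S$ be the set of valuations obtained in this way. Since $\sigma$ has order zero along every prime divisor of $X$, formula \eqref{eq:kodaira} gives $\nu_P=0$ and $m_P=1$ for $P\in\mathcal S$.

The set $\mathcal S$ consists of all prime divisors on $B_0$ and finitely many other valuations. In particular $B_0$ is a crepant base. By Lemma~\ref{lem:boundary}, the other valuations have log discrepancy at most one for a klt pair on $B_0$. By \cite[Corollary~1.4.3]{BCHM}, there is a $\Q$-factorial projective model $B\to B_0$ whose set of prime divisors is exactly $\mathcal S$. It is again a crepant base.

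Suppose that $K_B$ is pseudoeffective. Then $\Delta=0$ in Lemma~\ref{lem:boundary}, so $\dv g=-12L$ on $B$. By \eqref{eq:L}, the functions $a^3/g$ and $b^2/g$ have no poles and are constant. Moreover, the order of $g$ along every prime divisor of $X$ is divisible by $12$. The normalization $X'$ of $X$ in $\C(X)(g^{1/12})$ is therefore a quasi-\'etale cover. Over $K(g^{1/12})$ the Jacobian of $\cE$ is a constant elliptic curve $E_0$. As in \eqref{eq:psi}, we obtain a dominant rational map $X'\dashrightarrow E_0$. Since $X'$ is klt, it has rational singularities, and so $h^1(X',\OO_{X'})>0$. This contradicts $\widetilde q(X)=0$.
\end{proof}

\section{Free curves on a Fano base}\label{sec:fano}

In this section $B$ is a crepant base of $\cE$ which is a klt Fano variety of dimension $d\geq2$. Thus $L=-K_B$ is ample. We call a Zariski open subset \emph{large} if its complement has codimension at least two.

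Let $\widehat B:=\Spec\bigoplus_{i\in\Z}\OO(iL)$ be the $\C^*$-bundle over $B_{\mathrm{reg}}$ on which $a$ and $b$ are functions of weights $4$ and $6$. The invariant vector fields on $\widehat B$ form a vector bundle $\cA$ on $B_{\mathrm{reg}}$. It is an extension of the tangent bundle by the trivial bundle spanned by the Euler field. Define
\begin{equation}\label{eq:W} \cW:=\ker\bigl(\cA\longrightarrow\OO(4L)\oplus\OO(6L),\quad w\longmapsto(w(a),w(b))\bigr). \end{equation}
These are the directions in which the Weierstrass equation does not change. The Euler field maps to $(4a,6b)\neq0$. Hence $\cW$ injects into the tangent sheaf and has rank at most $d$.

We also need a projective model of the Jacobian. Put $R:=\bigoplus_{i\geq0}H^0(B,iL)$, and let $V$ be the normalization of
\[ \Proj R[x,y]/(y^2-x^3-ax-b),\qquad\deg x=2,\quad\deg y=3. \]
Outside the finite set where $R_{>0}$ vanishes, $V$ maps to $B$ with one-dimensional fibers. Over $B_{\mathrm{reg}}$, it is the normalization of the quotient by $\C^*$ of the hypersurface
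\begin{equation}\label{eq:hypersurface} \{y^2=x^3+ax+b\}\subset\widehat B\times\C^2. \end{equation}
The smooth points of the cubic fibers over $B_{\mathrm{reg}}$ form a large smooth open subset $V^\circ\subset V$. The form $\sigma=\xi\wedge dx/y$ generates the canonical bundle of $V^\circ$, because $\nu_P=0$ on $B$. It is holomorphic on a resolution of $V$, because $\nu_P\geq0$ for all $P$. Consequently $K_V\sim0$, the singularities of $V$ are canonical, and $V$ is not uniruled.

\begin{lemma}\label{lem:noforms}
Let $B^\circ\subset B_{\mathrm{reg}}$ be a large open subset on which $\cW$ is locally free. Then $H^0(B^\circ,\bigwedge^r\cW)=0$ for all $r\geq1$.
\end{lemma}
\begin{proof}
We may assume that $r\leq d$. A local section of $\cW$ defines an invariant vector field on $\widehat B\times\C^2$ which annihilates $x$ and $y$. By \eqref{eq:W} it is tangent to \eqref{eq:hypersurface}, so it descends to $V^\circ$. This embeds the pullback of $\cW$ in the tangent sheaf of $V^\circ$. Contracting a nonzero section of $\bigwedge^r\cW$ with $\sigma$ gives a nonzero holomorphic $(d+1-r)$-form on a large open subset of $V$. Since $V$ is klt, this form extends to any resolution $\widetilde V$ \cite[Theorem~1.4]{GKKP}. By Hodge symmetry and Serre duality, $H^r(\widetilde V,\omega_{\widetilde V})\neq0$.

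Choose $\widetilde V$ with a morphism $\pi:\widetilde V\to B$ that factors through a resolution of $B$. The properties of $\sigma$ give $\pi_*\omega_{\widetilde V}=\OO_B\cdot\sigma$. Since $B$ has rational singularities, Koll\'ar's theorems \cite[I, Theorem~2.1 and Proposition~7.6; II, Theorem~3.4]{KollarHDI} give $R^1\pi_*\omega_{\widetilde V}\cong\omega_B$ and $R^i\pi_*\omega_{\widetilde V}=0$ for $i\geq2$. By Kawamata--Viehweg vanishing and Serre duality on the Fano variety $B$,
\[ H^r(B,\OO_B)=0,\qquad H^{r-1}(B,\omega_B)\cong H^{d+1-r}(B,\OO_B)^*=0\qquad(1\leq r\leq d). \]
The Leray spectral sequence gives $H^r(\widetilde V,\omega_{\widetilde V})=0$, a contradiction.
\end{proof}

Fix a total space $f:X\to B$ of $\cE$. By \eqref{eq:smooth}, there is a large open subset $B^\circ\subset B_{\mathrm{reg}}$ such that $f$ is smooth at some point of every fiber over $B^\circ$. Since $\cA/\cW$ is torsion-free, we may also assume that $\cW$ is a subbundle of $\cA$ on $B^\circ$. A general deformation of a free curve avoids any given subset of codimension two \cite[II.3.7]{KollarRC}. By Theorem~\ref{thm:free}, free morphisms $\PP^1\to B^\circ$ therefore exist.

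Let $M$ be an irreducible component of the space of such morphisms $\varphi$, and put $\chi:=\deg\varphi^*L$. Then $\chi\geq2$, the variety $M$ is smooth of dimension $\chi+d$, and the evaluation map $M\times\PP^1\to B^\circ$ is smooth \cite[\S II.3]{KollarRC}. Let $\widehat M\to M$ be the $\C^*$-bundle of isomorphisms $\varphi^*\OO(L)\cong\OO(\chi)$. A point of $\widehat M$ is a lift $\widehat\varphi:\C^2\setminus\{0\}\to\widehat B$ of $\varphi$ which is homogeneous of degree $\chi$. The tangent space at this point is $H^0(\PP^1,\varphi^*\cA)$. Define
\[ \mu:\widehat M\longrightarrow H^0(\PP^1,\OO(4\chi))\oplus H^0(\PP^1,\OO(6\chi)),\qquad\widehat\varphi\longmapsto(a\circ\widehat\varphi,\,b\circ\widehat\varphi). \]
Its differential is induced by the map in \eqref{eq:W}. A general $\varphi$ meets the open set where that map has maximal rank, and then
\begin{equation}\label{eq:kernel} \ker d\mu_{\widehat\varphi}=H^0(\PP^1,\varphi^*\cW). \end{equation}

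\begin{lemma}\label{lem:nonpositive}
For general $\varphi\in M$, the bundle $\varphi^*\cW$ has no summand of positive degree.
\end{lemma}
\begin{proof}
Fix $t_0\in\PP^1$ and a lift $\widehat t_0\in\C^2\setminus\{0\}$. If the lemma fails, then $H^0(\varphi^*\cW(-t_0))\neq0$ for general $\varphi$. By \eqref{eq:kernel}, the map $\widehat\varphi\mapsto(\mu(\widehat\varphi),\widehat\varphi(\widehat t_0))$ has positive-dimensional general fibers. Through a general point of $\widehat M$ there is thus an irreducible curve $(\widehat\varphi_s)_{s\in S}$ on which this map is constant. The maps $\varphi_s$ are not all equal, because a lift is determined by $\varphi_s$ and its value at $\widehat t_0$.

Let $Y_0\to\PP^1$ be the family of affine cubics defined by the common value $\mu(\widehat\varphi_s)$, with the singular points of the fibers removed. The maps $\widehat\varphi_s\times\mathrm{id}_{\C^2}$ induce morphisms $\Phi_s:Y_0\to V$ covering $\varphi_s$, and these agree on the fiber over $t_0$. Choose a point $u$ in that fiber and an irreducible curve $\Gamma\subset Y_0$ through $u$ which dominates $\PP^1$. Restricting the $\Phi_s$ gives a nonconstant family of morphisms from the smooth projective model of $\Gamma$ to $V$, all sending a point over $u$ to the same point $\Phi_s(u)$. By bend-and-break \cite[Corollary~1.7]{KM}, a rational curve in $V$ passes through $\Phi_s(u)$.

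Since $\varphi$ is a general free curve, $\varphi(t_0)$ is a general point of $B$, and $u$ was arbitrary. Hence $V$ is uniruled, a contradiction.
\end{proof}

We now remove the trivial summands, using the gluing method of Koll\'ar, Miyaoka, and Mori \cite[\S II.7]{KollarRC}.

\begin{proposition}\label{prop:effective}
Suppose that $B$ is $\Q$-factorial of Picard number one. Then $M$ can be chosen so that $H^0(\PP^1,\varphi^*\cW)=0$ for general $\varphi\in M$.
\end{proposition}
\begin{proof}
Let $r$ be the minimum of $h^0(\varphi^*\cW)$ over all free $\varphi:\PP^1\to B^\circ$, and let $M$ be a component on which it is attained. By semicontinuity and Lemma~\ref{lem:nonpositive}, there is a nonempty Zariski open subset $M'\subset M$ on which $\varphi^*\cW$ is the sum of $\OO^{\oplus r}$ and line bundles of negative degree. For $(\varphi,t)\in M'\times\PP^1$, evaluation at $t$ identifies $H^0(\varphi^*\cW)$ with an $r$-dimensional subspace $\Pi(\varphi,t)$ of the fiber of $\cW$ at $\varphi(t)$.

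We claim that $\Pi(\varphi,t)$ depends only on the point $\varphi(t)$. Suppose that $\varphi_1(t_1)=\varphi_2(t_2)$, and glue the two maps at these points. On the resulting nodal curve, the space of sections of the pullback of $\cW$ is $\Pi(\varphi_1,t_1)\cap\Pi(\varphi_2,t_2)$. Both components are free, so the nodal map deforms to free morphisms $\PP^1\to B^\circ$ \cite[II.7.6]{KollarRC}. Semicontinuity and the minimality of $r$ give
\[ \dim\bigl(\Pi(\varphi_1,t_1)\cap\Pi(\varphi_2,t_2)\bigr)\geq r, \]
which proves the claim.

Let $B^1\subset B^\circ$ be the image of the smooth morphism $M'\times\PP^1\to B^\circ$. The morphism $\Pi$ from $M'\times\PP^1$ to the Grassmann bundle of $\cW$ is constant on the fibers over $B^1$. It descends to a rank $r$ subbundle $\cP\subset\cW|_{B^1}$ with $\varphi^*\cP\cong\OO^{\oplus r}$ for $\varphi\in M'$. Every prime divisor on $B$ is ample, so it meets $\varphi(\PP^1)\subset B^1$. Hence $B^1$ is large. The Weil divisor class $\det\cP$ has degree zero on $\varphi$, so it is numerically trivial. It is torsion because $H^1(B,\OO_B)=0$.

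Let $B'\to B$ be the associated cyclic cover. It is \'etale over $B^1$ and trivializes $\det\cP$, and $B'$ is a klt Fano variety \cite[Proposition~5.20]{KM}. Moreover, $B'$ is a crepant base for the pullback of $\cE$. Indeed, $\sigma$ pulls back to a holomorphic form, and $\nu_P,m_P$ are unchanged by unramified extensions. Over $B^1$, the sheaf \eqref{eq:W} of $B'$ is the pullback of $\cW$. The inclusion $\det\cP\subset\bigwedge^r\cW$ gives a nonzero section of its $r$-th exterior power. Lemma~\ref{lem:noforms}, applied to $B'$, forces $r=0$.
\end{proof}

\begin{theorem}\label{thm:fano}
Suppose that $\cE$ has a crepant base $B$ which is a $\Q$-factorial klt Fano variety of Picard number one and dimension $d\geq2$. Then rational curves are dense in every total space $X$ of $\cE$.
\end{theorem}
\begin{proof}
Take $f:X\to B$ and $B^\circ$ as above, and $M$ as in Proposition~\ref{prop:effective}. Put $\cY:=X\times_B(M\times\PP^1)$. The projection $\cY\to X$ is smooth, so $\cY$ is smooth and dominates $X$. After shrinking $M$, generic smoothness makes $\cY\to M$ a family of elliptic surfaces $Y_\varphi$. By the choice of $B^\circ$, they have no multiple fibers.

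A general $\varphi$ meets the zero divisors of the nonzero sections among $a,b$ transversely at general points. Hence $\mu(\widehat\varphi)$ is a minimal Weierstrass equation for the Jacobian of $Y_\varphi$, and $p_g(Y_\varphi)=\chi-1\geq1$. By \eqref{eq:kernel} and Proposition~\ref{prop:effective}, we may shrink $M$ so that $\mu$ has finite fibers. The preimage of a $\mathrm{GL}_2$-orbit is then a $\C^*$-invariant subset of $\widehat M$ of dimension at most four. Each Jacobian fibration thus occurs on a subset of $M$ of dimension at most three. The number of moduli is at least
\[ \dim M-3=\chi+d-3\geq\chi-1=p_g. \]

By Theorem~\ref{thm:NL}, sections are dense in $Y_\varphi$ for a dense set of $\varphi\in M$. Since $\cY\to M$ is open, these sections are dense in $\cY$. Their images in $X$ are rational curves, because each $\varphi$ is nonconstant, and their union is dense.
\end{proof}

\section{Mori fiber spaces and the density theorem}\label{sec:proof}

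\begin{proposition}\label{prop:induction}
Suppose that $\cE$ has a $\Q$-factorial crepant base $B$ such that $K_B$ is not pseudoeffective. Then rational curves are dense in every total space $X$ of $\cE$.
\end{proposition}
\begin{proof}
We use induction on $d=\dim B$. If $d=1$, then $B=\PP^1$ and $\deg L=2$. The relatively minimal model of $X$ has no multiple fibers and has $\chi=2$. It is a K3 surface, and Proposition~\ref{prop:K3} applies.

Let $d\geq2$. By Lemma~\ref{lem:boundary}, $B$ is klt. By \cite[Corollary~1.3.3]{BCHM}, a $K_B$-minimal model program ends with a Mori fiber space. The program extracts no divisors, so its output is again a crepant base. We may therefore assume that $B$ has a Mori fiber space structure $B\to Z$ and that $f:X\to B$ is a morphism. If $Z$ is a point, Theorem~\ref{thm:fano} applies.

Suppose that $\dim Z>0$, and let $z\in Z$ be general. The fiber $B_z$ is a klt Fano variety with $1\leq\dim B_z<d$, and $X_z$ is a total space for the generic fiber of $X_z\to B_z$. We check that $B_z$ is a crepant base. Dividing $\sigma$ by a local volume form on $Z$ gives a nonzero holomorphic form $\xi_z\wedge dx/y$ on $X_z$. Hence the numbers $\nu$ are nonnegative for all divisorial valuations of $\C(B_z)$.

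A fixed subset of codimension two in $B$ meets $B_z$ in codimension at least two. By generic smoothness, $B_z$ meets a fixed reduced divisor transversely at the generic points of the intersection. The divisors of $a$, $b$, and $\xi_z$ on $B_z$ are therefore the restrictions of those of $a$, $b$, and $\xi$, with the same multiplicities. This gives $\nu=0$ along every prime divisor of $B_z$. The image of the smooth locus of $f$ contains a large open subset of $B$, and hence of $B_z$. By \eqref{eq:smooth}, we also have $m=1$ along every prime divisor of $B_z$.

A small $\Q$-factorialization of $B_z$ is thus a crepant base whose canonical class is not pseudoeffective. By induction, rational curves are dense in $X_z$. The general fibers $X_z$ cover a nonempty Zariski open subset of $X$, so rational curves are dense in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Corollary~V.4.9]{NakayamaZ}, the class $K_X$ is torsion. Its index one cover $X'\to X$ is quasi-\'etale, $X'$ has canonical singularities, $K_{X'}\sim0$, and $\widetilde q(X')=0$. The branch locus has codimension at least two, so it misses the general fiber of the genus one fibration $X\to B$. The Stein factorization of $X'\to B$ is therefore a genus one fibration. By Propositions~\ref{prop:base} and~\ref{prop:induction}, rational curves are dense in a resolution of $X'$. They are consequently dense in $X$.
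\end{proof}

\end{document}
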